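\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\emph{#1.}\enspace}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
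\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Skew Products over Recurrent Bases]{No Wandering Fatou Components for Polynomial Skew Products over Recurrent Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the base orbit of a wandering Fatou component of a polynomial skew product over a bounded open set leaves every compact subset of the base.
The base may have any dimension, and no condition is placed on its multipliers or on the fiber critical points.
This removes both invertibility and the invariant measure from Ye's relative area theorem, and it covers bases that rotate in some directions and contract in others.
For an endomorphism of $\PP^{m+1}$ fibered over an endomorphism of $\PP^m$, it follows that the base orbit of every wandering Fatou component converges to the Julia set of the base.
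In particular, a regular polynomial skew product on $\PP^2$ can have wandering components only over parabolic basins.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Rational maps have no wandering Fatou components \cite{Sullivan}.
In dimension two, Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} found polynomial skew products that do have them.
In these examples the base orbit tends to a parabolic point, and so to the boundary of its Fatou component.
Ye \cite{Ye} recently used hyperbolic area to exclude wandering components over rotation domains.
We show that escape of the base orbit is necessary for wandering, for every base and in every dimension.

Let $V\subset\C^m$ be bounded and open, and let $T:V\to V$ be an open holomorphic map.
We consider
\begin{equation}\label{eq:skew}
 F(z,w)=(Tz,q_z(w)),\qquad q_z(w)=\sum_{k=0}^d a_k(z)w^k,\qquad d\ge2,
\end{equation}
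where $a_0,\dots,a_d$ and $1/a_d$ are bounded holomorphic functions on $V$.
Write $F^n(z,w)=(T^nz,Q_{n,z}(w))$ and $\pi(z,w)=z$.
Fix $R>1$ such that $|q_z(w)|>2|w|$ for $|w|\ge R$.
Let $K$ be the set where $|Q_{n,z}(w)|\le R$ for all $n$, and let $\B$ be its interior.
Since $F$ is open, $F^{-1}(\B)=\B$.
A component $U$ of $\B$ is \emph{wandering} if the components containing $F^n(U)$, $n\ge0$, are pairwise distinct.

Ye's relative area theorem \cite[Theorem~8.1]{Ye} excludes wandering components when $T$ is a biholomorphism preserving an absolutely continuous probability of full support.
A single contracting direction in the base destroys this hypothesis.

\begin{question}\label{q:local}
Is recurrence of the base enough to exclude wandering components?
\end{question}

\begin{maintheorem}\label{thm:A}
Let $F$ be as in \eqref{eq:skew}, and let $U$ be a wandering component of $\B$.
Then, for every $z\in\pi(U)$, the sequence $(T^nz)$ has no accumulation point in $V$.
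\end{maintheorem}

By Poincar\'e recurrence, Theorem~\ref{thm:A} contains Ye's theorem.
The case of his theorem in which $T$ is unitary is used in the last step of our proof.
The elliptic case had been treated earlier by Peters and Raissy \cite{PR}, under a hypothesis on the critical orbits.
For a one-dimensional base with an attracting fixed point, wandering components were excluded by Lilov \cite{Lilov} for multiplier zero and by Ji \cite{Ji20} for small multipliers.
Peters and Smit \cite{PS} and Ji \cite{Ji23} assumed expansion on the invariant fiber, and Ji and Shen \cite{JS} settled the unicritical case.
The corresponding assertion for individual vertical disks is false, as Peters and Vivas \cite{PV} showed.

Ji and Shen left the following global problem open.

\begin{question}[cf.\ {\cite[Section~1.1]{JS}}]\label{q:global}
Can a regular polynomial skew product have a wandering Fatou component in the basin of an attracting invariant line?
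\end{question}

We answer it as part of a statement in all dimensions.
Call a holomorphic endomorphism of $\PP^{m+1}$ of degree $d\ge2$ \emph{fibered} if it has the form
\[
 F[z:w]=[P(z):q(z,w)],\qquad z\in\C^{m+1},\quad w\in\C;
\]
see \cite{DT} for this class.
Its base is the endomorphism $T[z]=[P(z)]$ of $\PP^m$, and $\pi[z:w]=[z]$.

\begin{maintheorem}\label{thm:B}
Let $U$ be a wandering Fatou component of a fibered endomorphism of $\PP^{m+1}$.
Then $\pi(U)$ lies in the Fatou set of $T$, and the orbit of each of its points accumulates only on the Julia set of $T$.
\end{maintheorem}

\begin{maincorollary}\label{cor:C}
Let $F(z,w)=(p(z),q(z,w))$ be a regular polynomial skew product of degree $d\ge2$.
Every wandering Fatou component of $F$ in $\PP^2$ lies over the basin of a parabolic cycle of $p$.
\end{maincorollary}

Ye's global criterion \cite[Theorem~E]{Ye} is the case in which $p$ has neither parabolic cycles nor finite attracting cycles.
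The examples of \cite{ABDPR} show that the exception in Corollary~\ref{cor:C} does occur.
We do not determine which skew products over a parabolic basin have wandering components.

As in \cite{Ji20,JS}, the proof rests on a lower bound for the vertical derivative.
In one variable, such bounds come from the fact that a close return with too much contraction creates an attracting cycle; this is the principle used by Przytycki \cite{Prz} and by Levin, Przytycki and Shen \cite{LPS}.
Two difficulties arise here.
Over an irrational rotation a close return creates no cycle, because the base point drifts.
We handle this by continuing recurrent critical graphs along the rotation (Proposition~\ref{prop:traps}).
Also, the vertical disks can be much smaller than the perturbation coming from the contracting directions.
We handle this by transferring returns from a positive-measure set of fibers to the limit fiber (Lemma~\ref{lem:transfer}).

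Section~\ref{sec:background} gives a normal form for the base and the results that we quote.
Section~\ref{sec:graphs} studies limit graphs and traps.
Section~\ref{sec:returns} shows that exponential contraction forces deep critical returns, and Section~\ref{sec:transfer} proves the transfer lemma.
Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}, and the global results in Section~\ref{sec:global}.

\section{Background}\label{sec:background}

\subsection{Recurrent bases}

The next lemma is a version of the known structure theory of recurrent domains \cite{Bedford,FS,FR}.
Manifolds and balls of dimension zero are allowed.

\begin{lemma}\label{lem:base}
Let $T:V\to V$ be as in \eqref{eq:skew}, or let $V$ be the Fatou set of an endomorphism $T$ of $\PP^m$ of degree at least two.
Suppose that the orbit of some point of an open set $O\subset V$ accumulates in $V$.
Then there are an open set $N\Subset V$, meeting a forward image of $O$, and a holomorphic submersive retraction $\rho:N\to M$ onto a submanifold, such that the following holds after replacing $T$ by an iterate.
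\begin{enumerate}[label=\textup{(\roman*)}]
\item $T(N)\subset N$ and $\rho T=T\rho$.
\item In suitable coordinates, $M$ is a bounded product of annuli and disks, $T|_M$ is unitary, and the closure $G$ of its powers is a torus.
\item There are uniformly bi-Lipschitz biholomorphisms $\iota_x$ from the unit ball $\BB$ onto $\rho^{-1}(x)$, Borel in $x\in M$, with $\iota_x(0)=x$ and $\|\iota_{Tx}^{-1}T\iota_x(y)\|\le\|y\|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_\infty\in V$ be an accumulation point of the orbit, and let $\Omega$ be its component.
In both cases the iterates are normal, and $\Omega$ is a Kobayashi hyperbolic submanifold of an affine space.
For Fatou components this follows from \cite{Ueda}.
By equicontinuity, $z_\infty$ is recurrent.

The limits of iterates that fix $z_\infty$ preserve a small Kobayashi ball about it, and on this ball they form a nonempty compact semigroup.
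Let $\rho$ be an idempotent of this semigroup.
It extends to $\Omega$ as a limit of iterates $T^{n_l}$.
By the identity theorem, $\rho$ retracts the component $\Omega'\ni z_\infty$ of $\rho^{-1}(\Omega)$ onto a connected submanifold $M'$.
A forward image $O'$ of $O$ meets $\Omega'$.
For large $l$, the map $T^{n_l}$ preserves $\Omega'$; replace $T$ by it.
Being idempotent, $\rho$ is a limit of iterates of every power of $T$.

On $M'$ a sequence of iterates tends to the identity, so $T|_{M'}$ is an automorphism.
The closure $G$ of the group it generates in the Lie group $\operatorname{Aut}(M')$ is monothetic and is not a discrete infinite cyclic group.
Hence $G$ is compact.
After passing to an iterate, it is a torus.

By Fourier expansion on $G$, every holomorphic function on $M'$ is a limit of sums of eigenfunctions of $G$.
The characters that occur have trivial common kernel, so they generate the dual group.
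Outside a proper analytic set, products and quotients therefore give nonvanishing eigenfunctions $e_1,\dots,e_a$ whose characters form a basis.
Choose $x_0\in\rho(O'\cap\Omega')$ outside that set.
Every eigenfunction is a monomial in the $e_l$ times an invariant function.
We can thus complete $(e_l)$ by invariant functions to local coordinates at $x_0$.
The resulting map is equivariant and injective on $Gx_0$, so it is biholomorphic near $Gx_0$.
This gives a neighborhood $M\Subset M'$ of $Gx_0$ as in (ii).

Near $M$, the fibers of $\rho$ are graphs over their tangent spaces.
Let $N$ be the union of the pieces over balls of a fixed small radius, and define $\iota_x$ by a Borel choice of orthonormal frames.
An iterate close to $\rho$ satisfies (iii), by the Schwarz lemma.
Finally, the orbit of a point of $O'\cap\rho^{-1}(x_0)$ enters $N$.
\end{proof}

\subsection{Small values of holomorphic functions}

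Let $\V'\Subset\V$ be polydisks, and let $\Prob$ and $\Ex$ denote normalized Lebesgue measure and mean on $\V'$.
For a bounded holomorphic function $h\not\equiv0$ on $\V$, put $\nn(h)=1+|\log\sup_{\V'}|h||$.
Then
\begin{equation}\label{eq:psh}
 \Prob\bigl(\log|h|\le-t\,\nn(h)\bigr)\le Ce^{-\alpha t}\quad(t>0),
 \qquad \Ex\bigl(|\nabla h|/|h|\bigr)\le C\,\nn(h).
\end{equation}
Here $C,\alpha>0$ depend only on the polydisks and on the bound for $h$.
Changing $\V'$ changes $\nn(h)$ by a bounded factor.
These are standard consequences of the compactness of the family of plurisubharmonic functions $\log|h|/\nn(h)$; see \cite[Section~3.2]{H2} and \cite[Theorem~4.4.5]{H1}.

\subsection{Two quoted theorems}

\begin{theorem}[Ye {\cite[Theorem~8.1]{Ye}}]\label{thm:Ye}
Suppose that in \eqref{eq:skew} the map $T$ is a biholomorphism preserving an absolutely continuous probability of full support.
Then every component of $\B$ is eventually periodic.
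\end{theorem}

For a base reduced to a point, this is Sullivan's theorem for polynomials.

\begin{theorem}[Ruelle {\cite[Corollary~2.2]{Ruelle}}]\label{thm:Ruelle}
Let $\mathcal L^k$ be the $k$-step products of a bounded measurable cocycle of compact operators on a separable Hilbert space, over a probability-preserving map.
Almost everywhere, $((\mathcal L^k)^*\mathcal L^k)^{1/2k}$ converges in norm to a compact operator.
For each $\varphi\ne0$, the sequence $\|\mathcal L^k\varphi\|^{1/k}$ then tends to the largest eigenvalue of the limit whose eigenspace is not orthogonal to $\varphi$.
\end{theorem}

\section{Limit graphs and critical traps}\label{sec:graphs}

In Sections~\ref{sec:graphs}--\ref{sec:proof} the base is a set $N$ as in Lemma~\ref{lem:base}, and $U$ is a wandering component.
We write $f$ for the restriction of $F$ to $M\times\C$.

\subsection{Notation}

Fix a coordinate polydisk $\V\Subset U$ with coordinates $\xi=(x,y,\zeta)$, where $x=\rho(z)$ ranges over a polydisk $A\subset M$ and $\zeta=w$.
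We also allow $\V$ to be a polydisk in $U\cap(M\times\C)$, in which case $y$ is absent.
Let $\V'$ and $A'$ be the concentric polydisks of half the size, and let $A''$ have three quarters of the size of $A$.
Normalize Lebesgue measure on $M$ so that $A'$ has measure one.

Write $F^k(\xi)=(z_k,w_k)$, and put
\begin{gather*}
 h_k=q_{z_k}'(w_k),\qquad \nn_k=\nn(h_k),\qquad
 v_k=\log|\partial_\zeta w_k|=\sum_{l<k}\log|h_l|,\\
 d_k=\min\{1,\dist(w_k,\Crit q_{z_k})\},\qquad \ell_k=-\log d_k.
\end{gather*}
The coefficients of $q_{z_k}$ and $q_{T^kx}$ differ by $O(2^{-k})$, and their critical sets by $O(2^{-k/d})$.
Since $C^{-1}d_k^{\,d-1}\le|h_k|\le Cd_k$, we have
\begin{equation}\label{eq:depth}
 \nn_k\le C(1+\ell_k)\ \text{ on }\V',\qquad
 \Prob(\ell_k\ge t\,\nn_k)\le Ce^{-\alpha t}.
\end{equation}

Factoring $q'_{z_k}$ shows that $q_{z_k}$ maps $D(w_k,t)$ into $D(w_{k+1},\Phi_k(t))$, where
\[
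 \Phi_k(t)=|h_k|\,t\,(1+t/d_k)^{d-1}.
\]
Put $\Phi_{i,k}=\Phi_{k-1}\circ\dots\circ\Phi_i$.
By induction,
\begin{equation}\label{eq:linear}
 \sum_{i\le k<j}\frac{te^{v_k-v_i}}{d_k}\le\frac1{4d}
 \quad\Longrightarrow\quad
 \Phi_{i,k}(t)\le2te^{v_k-v_i}\quad(i\le k\le j).
\end{equation}

\subsection{Exponents of limit graphs}

Let $\Lambda\subset G\times\mathcal O(\V)$ be the compact set of limit points of $(T^k|_M,w_k)$.
It is invariant under $\hat f(g,\gamma)=(Tg,q_{gx}(\gamma))$.
Since $U$ is wandering,
\begin{equation}\label{eq:julia}
 (gx,\gamma(\xi))\in K\setminus\B\qquad((g,\gamma)\in\Lambda,\ \xi\in\V).
\end{equation}

\begin{lemma}\label{lem:exponent}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\nu$ is an ergodic probability on $\Lambda$ and $\xi_0=(x_0,y_0,\zeta_0)\in\V$, then $\int\log|q'_{gx_0}(\gamma(\xi_0))|\,d\nu\ge0$.
\item Fix $L,\eps>0$.
Uniformly for $b\le n$ and $\xi\in\V'$, only $o(n)$ times $i\le b$ satisfy $|h_i\cdots h_{k-1}|\le e^{L-\eps(k-i)}$ for all $k\in[i,b]$.
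\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (i) fails.
Let $H(g,\gamma)$ be the supremum of $|q'_{gx}(w)|$ over $|x-x_0|\le\beta$ and $|w-\gamma(x,y_0,\zeta_0)|\le\beta$.
For small $\beta>0$, monotone convergence gives $\int\log H\,d\nu=-\chi<0$.
By Birkhoff's theorem, the values $H_k$ of $H$ along the orbit of some $(g,\gamma)$ satisfy $H_0\cdots H_{n-1}=e^{-\chi n+o(n)}$.
In particular, $H_k\cdots H_{n-1}\le C(3/2)^k$ for all $n\ge k$.

Take $(z,w)$ near $(gx_0,\gamma(\xi_0))$, and write $\rho z=gx$.
Let $t_k$ be the distance between the fiber coordinates of its orbit and of the orbit of $(gx,\gamma(x,y_0,\zeta_0))$.
As long as $t_k\le\beta$,
\[
 t_{k+1}\le H_kt_k+C2^{-k}|z-\rho z|.
\]
Thus $t_k\le C(t_0+|z-\rho z|)\le\beta$ for all $k$.
A neighborhood of $(gx_0,\gamma(\xi_0))$ therefore lies in $K$, contrary to \eqref{eq:julia}.

If (ii) fails, pass to a limit $\xi_0$ of the points concerned and to a limit of the empirical measures of $(T^k,w_k)_{k\le n}$.
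The limit measure is invariant and carried by $\Lambda$.
It charges the closed set on which, for every $l$, the $l$-step vertical derivative at $\xi_0$ has modulus at most $e^{L-\eps l}$.
One of its ergodic components contradicts (i).
\end{proof}

\subsection{Traps}

Call $(g,\gamma)\in\Lambda$ \emph{critical} if $q'_{gx}(\gamma)\equiv0$.
Then $\gamma(\xi)=c(gx)$, where $c$ is holomorphic on $gA$ and its graph lies in $K$.
Fix $0<\eta<1/2$.
We say that $X\in gA''$ has a \emph{trap} of period $p\ge1$ and radius $\delta<1$ if $T^pX\in gA$ and
\[
 Q_{p,X}\bigl(D(c(X),\delta)\bigr)\subset D\bigl(c(T^pX),\delta^{1+\eta}\bigr).
\]

\begin{proposition}\label{prop:traps}
For each critical limit graph and each $\eta$, there are $\tau,\alpha>0$ with the following property.
If $\|T^p-I\|<\tau$ and $\delta<\tau$, then the set of $X\in gA''$ having a trap of period $p$ and radius at most $\delta$ has measure at most $\delta^\alpha$.
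\end{proposition}

\begin{proof}
Put $\phi_p(X)=Q_{p,X}(c(X))-c(T^pX)$.
A trap of radius at most $\delta$ forces $|\phi_p(X)|\le\delta$.
If $\sup_{gA''}|\phi_p|$ is bounded below for all $p\ge1$ with $T^p$ near $I$, the assertion follows from \eqref{eq:psh}.
We may therefore assume that
\begin{equation}\label{eq:recurrent}
 T^{n_l}\to I,\qquad \phi_{n_l}\to0\ \text{ on }gA''
\end{equation}
for some integers $n_l\ge1$.
We show that there are then no traps at all when $\tau$ is small.
Suppose instead that $X_j$ has a trap of period $p_j$ and radius $\delta_j$, where $T^{p_j}\to I$, $\delta_j\to0$ and $X_j\to X_*\in gA$.

\proofstep{Continuation of the critical graph}
Consider the space of germs of holomorphic functions on $M$ whose graphs lie in $K$ and consist of fiber critical points.
Let $W$ be its component containing the germs of $c$.
The projection $\varpi:W\to M$ is a local biholomorphism with at most $d-1$ points in each fiber.
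Regard $gA$ as a subset of $W$, extend $c$ to $W$, and put $\sigma=(\varpi,c):W\to K$.
A \emph{lift} of $g'\in G$ is a holomorphic map $\psi:W\to W$ with $\varpi\psi=g'\varpi$.
We use the following principle.
\begin{enumerate}
\item[$(*)$] Let $\sigma_l=(g_l\varpi,c_l):W\to K$ be holomorphic, with $g_l\to g'$ in $G$.
Suppose that $\sigma_l\to\sigma\psi$ on a nonempty open set, where $\psi$ is a local lift of $g'$.
Then $\psi$ extends to a lift, and $\sigma_l\to\sigma\psi$ on $W$.
\end{enumerate}
Indeed, the limit exists on $W$ by Vitali's theorem.
It takes values in $K$, and it is critical by the identity theorem.
Its germs define a continuous map from $W$ to the space of germs, and the image meets $W$.

In particular, \eqref{eq:recurrent} gives $f^{n_l}\sigma\to\sigma$ on $W$.
Since $W$ has finitely many sheets over any ball, $(*)$ also shows that the lifts form a compact semigroup $\widetilde H$.
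An idempotent lift is the identity on its open image, and hence on $W$.
So $\widetilde H$ is a compact group.
It projects with finite kernel onto a closed subgroup $H$ of $G$.
The Lie algebra $\mathfrak h$ of $H$ therefore acts on $W$ by lifts $\psi_t$ of $e^t$, $t\in\mathfrak h$.

Write $T^{p_j}=e^{t_j'+t_j''}$, where $t_j'\in\mathfrak h$, $t_j''\perp\mathfrak h$, and both tend to zero.
Choose a ball $B$ about $X_*$ and $\eps>0$ such that $e^tB\subset gA$ for $|t|\le3\eps$, and such that $e^t\notin H$ whenever $t\perp\mathfrak h$ and $|t|=\eps$.
For integers $s\ge0$ with $s|t_j''|\le2\eps$, define holomorphic functions $\Gamma_s$ on $B$, depending on $j$, by
\[
 (X,\Gamma_s(X))=f^{sp_j}\sigma\bigl(\psi_{-st_j'}(e^{-st_j''}X)\bigr).
\]
Put $X_j'=T^{p_j}X_j$.
For large $j$,
\begin{equation}\label{eq:Gamma}
 \Gamma_0=c,\qquad \Gamma_{s+1}(X_j')=Q_{p_j,X_j}(\Gamma_s(X_j)).
\end{equation}

\proofstep{The graphs do not cross}
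Because $f^{n_l}\sigma\to\sigma$ on $W$,
\[
 Q_{n_l,X}(\Gamma_s(X))-Q_{n_l,X}(c(X))\longrightarrow\Gamma_s(X)-c(X)
\]
locally uniformly on $B$.
The left side is divisible by $(\Gamma_s-c)^2$, since $c$ is critical.
A zero of $\Gamma_s-c$ of finite order would thus have at least twice that order.
Hence either $\Gamma_s\equiv c$, or
\[
 u_s=-\log\bigl(|\Gamma_s-c|/3R\bigr)
\]
is a positive pluriharmonic function on $B$.
In the latter case Harnack's inequality gives
\begin{equation}\label{eq:harnack}
 u_s(X_j')=(1+o(1))\,u_s(X_j)\qquad(j\to\infty),
\end{equation}
uniformly in $s$.

If $|\Gamma_s-c|<\delta_j$ at $X_j$, then the trap and \eqref{eq:Gamma} give $|\Gamma_{s+1}-c|<\delta_j^{1+\eta}$ at $X_j'$.
By \eqref{eq:harnack}, $|\Gamma_{s+1}-c|<\delta_j$ at $X_j$.
So this bound holds for all admissible $s$.
By Harnack's inequality again, $\Gamma_s\to c$ locally uniformly on $B$ as $j\to\infty$, uniformly in $s$.

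\proofstep{The drift lies in $H$}
Suppose that $t_j''\ne0$ for infinitely many $j$.
Along a subsequence choose $s_j$ with $s_jt_j''\to t''$, $|t''|=\eps$, and $\psi_{-s_jt_j'}\to\psi\in\widetilde H$.
Since $\Gamma_{s_j}\to c$, we can apply $(*)$ to $f^{s_jp_j}\sigma$ on $\psi(e^{-t''}B)$.
It shows that the limit of $e^{s_jt_j'}e^{s_jt_j''}$ lies in $H$.
Hence $e^{t''}\in H$, contrary to the choice of $\eps$.
Thus $t_j''=0$ for large $j$, and $\Gamma_s$ is defined for every $s\ge0$.

\proofstep{The contradiction}
Fix a large $j$.
There are $s_l\ge1$ with $f^{s_lp_j}\sigma\to\sigma$.
To obtain them, add $p_j$ of the integers in \eqref{eq:recurrent} that are congruent modulo $p_j$ and have rapidly increasing indices.
Along a subsequence, $\psi_{-s_lt_j'}$ tends to a lift $\psi$ of the identity, and $\Gamma_{s_l}\to c\circ\psi$.
There are only finitely many such lifts, and every $\Gamma_s$ is close to $c$.
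Hence $\Gamma_{s_l}\to c$.

Let $\varrho$ and $\varrho'$ be the values of $\sup_s|\Gamma_s-c|$ at $X_j$ and $X_j'$, so that $\varrho\le\delta_j$.
Apply the Schwarz lemma at the critical point $c(X_j)$.
It shows that all $\Gamma_s(X_j')$, $s\ge1$, lie within $2\delta_j^{\eta-1}\varrho^2$ of $\Gamma_1(X_j')$.
The same holds for their limit point $c(X_j')$.
Therefore
\[
 \varrho'\le4\delta_j^{\eta-1}\varrho^2\le4\varrho^{1+\eta}.
\]
By \eqref{eq:harnack}, this forces $\varrho=0$.
Thus $\Gamma_s\equiv c$, and $f^{sp_j}\sigma$ is critical on all of $W$ for every $s$.
So $\hat f^{sp_j}(g,\gamma)$ is critical for every $s$.
A limit of the empirical measures of $(g,\gamma)$ then has an ergodic component of exponent $-\infty$, contrary to Lemma~\ref{lem:exponent}.
\end{proof}

\subsection{Classes of times}\label{sec:classes}

Fix $\eta$ and $0<\mu\le1$.
For each critical limit graph, with data $(g,c)$, take $\tau$ as in Proposition~\ref{prop:traps}.
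Decrease it so that $g'\overline{A'}\subset gA''$ when $\|g'-g\|\le\tau$.
Decrease it further so that distinct critical points of $q_X$ are more than $4\tau$ apart for all $X\in gA''$ outside a set of measure $\mu/2$.
The corresponding \emph{class} consists of the times $k$ such that
\[
 \|T^k-g\|<\tau/2,\qquad |w_k-c(T^kx)|<\tau\ \text{ on }\overline{\V'}.
\]
By compactness, finitely many classes contain every $k$ for which $\nn_k$ exceeds some constant $\nn_*$.
Assign each such $k$ to one of these classes.

A critical limit graph arising from times in a given class agrees with $c$ on a set of positive measure, and hence everywhere.
Thus, within a class,
\begin{equation}\label{eq:classlimit}
 \sup_{\V'}|w_k-c(T^kx)|\longrightarrow0\quad\text{as }\nn_k\to\infty.
\end{equation}

Given $L_0$, call $k$ \emph{good} for $\xi$ if the following three conditions hold:
\begin{enumerate}[label=(\alph*)]
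\item $\nn_k>\nn_*$;
\item distinct critical points of $q_{T^kx}$ are more than $4\tau$ apart;
\item $T^kx$ has no trap of radius $e^{-L}$ and period $p$ with $L\ge L_0/2$, $p\le L^3$ and $\|T^p-I\|<\tau$.
\end{enumerate}
At a good time, $c(T^kx)$ is the critical point of $q_{T^kx}$ nearest to $w_k$.
Sum Proposition~\ref{prop:traps} over $p$ and over integer values of $L$, and use \eqref{eq:depth} when $\nn_k\le\nn_*$.
For all sufficiently large $L_0$, this gives
\begin{equation}\label{eq:good}
 \Prob(\ell_k>L_0\text{ and $k$ is not good})\le\mu\qquad(k\ge0).
\end{equation}

\section{Exponential contraction and deep returns}\label{sec:returns}

The following definition will be applied to two different measures of the size of $F^k(\V)$.

\begin{definition}\label{def:descent}
A \emph{descent} is given along an infinite set of integers $n$.
For each $n$ it consists of a number $S\ge n$, times $0\le a<b\le n$, a set $E\subset\V'$ with $\Prob(E)\ge1/2$, and positive measurable functions $r_a,\dots,r_b$ on $E$ with $r_{k+1}=|h_k|r_k$.
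We require:
\begin{enumerate}[label=(D\arabic*)]
\item $\sum_{a\le k<b}\nn_k=O(S)$.
\item Uniformly on $E$, $r_k\le e^{o(S)}d_k$ for $a\le k<b$, and $r_b\le e^{-\kappa_0S}$ for a constant $\kappa_0>0$.
\item For each $\eps>0$ there are times $a_\eps\in[a,b)$, nondecreasing in $\eps$, such that $\liminf a_\eps/n>0$ and $\Prob(E\cap\{r_{a_\eps}<e^{-\eps S}\})\le\eps$ for large $n$.
\end{enumerate}
\end{definition}

Fix a descent for the rest of this section.

\begin{lemma}\label{lem:record}
For each small $\eps>0$ there is $\kappa>0$ such that the following holds for large $n$ and all $\xi\in E$ outside a set of probability $2\eps$.
If $a_\eps\le b'\le b$ and $r_{b'}\le e^{-4\eps S}$, then some $i\in[a_\eps,b')$ satisfies
\begin{equation}\label{eq:record}
 \ell_i\ge\kappa S,\qquad d_i\le e^{3\eps S}r_i,\qquad
 d_ie^{v_k-v_i}\le e^{-\eps(k-i)}d_k\quad(i\le k\le b'),
\end{equation}
where $d_{b'}$ is to be read as $1$.
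\end{lemma}

\begin{proof}
By (D3) we may assume $r_{a_\eps}\ge e^{-\eps S}$.
For $a_\eps\le k\le b'$, put $J_k=-\ell_k-v_k-\eps k$, with $\ell_{b'}$ read as $0$.
Call $i<b'$ a \emph{record} if
\[
 \Delta_i=\min_{i<k\le b'}J_k-J_i>0.
\]
Records are a variant of Pliss times.
A record satisfies $\Delta_i\le J_{i+1}-J_i\le d\,\ell_i+C$, and
\begin{equation}\label{eq:jump}
 d_ie^{v_k-v_i}\le e^{-\Delta_i-\eps(k-i)}d_k\qquad(i<k\le b').
\end{equation}
We shall prove that, outside a set of probability $\eps$ independent of $b'$,
\begin{equation}\label{eq:shallow}
 \sum_{\text{records }i,\ \ell_i\le\kappa S}\Delta_i\le\eps S.
\end{equation}
This suffices.
Indeed, the sum over all records telescopes to $J_{b'}-\min J\ge J_{b'}-J_{a_\eps}\ge2\eps S$.
So there is a first record $i$ with $\ell_i>\kappa S$, and it satisfies $J_i\le J_{a_\eps}+\eps S$.
This inequality gives $d_i/r_i\le e^{2\eps S}d_{a_\eps}/r_{a_\eps}\le e^{3\eps S}$.

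\proofstep{Three negligible families}
By (D1) and \eqref{eq:depth}, there is $C_1\ge1$ with $\sum_{a\le k<b}\ell_k\le C_1S$ outside a set of probability $\eps/2$.
Put $\eta=\eps/(30dC_1)$.
Records with $\Delta_i\le6d\eta\ell_i$ contribute at most $\eps S/5$.

Next take the classes of Section~\ref{sec:classes} for $\eta$ and a small $\mu$.
By \eqref{eq:depth}, \eqref{eq:good} and Cauchy--Schwarz, the sum of $d\,\ell_k+C$ over times $k\in[a,b)$ that have $\ell_k>L_0$ and are not good has mean $O(\sqrt\mu\,S)$.
Choose $\mu$ so that this sum is at most $\eps S/5$ outside a set of probability $\eps/2$.
The classes are now fixed, while $L_0$ may still be increased.

For any fixed $L_0$, records with $\ell_i\le L_0$ contribute $o(n)$, by \eqref{eq:jump} and Lemma~\ref{lem:exponent}(ii).
It remains to treat good records with $\ell_i>L_0$ and $\Delta_i>6d\eta\ell_i$.

Since $\liminf a_\eps/n>0$, there is $\kappa_1>0$ such that the following two errors are at most $e^{-\kappa_1n}$ from time $a_\eps$ on.
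The first is the distance between $\Crit q_{z_k}$ and $\Crit q_{T^kx}$.
The second is the change in an orbit segment in $D(0,R+1)$, of length at most $\kappa_1n$, when each $q_{z_k}$ is replaced by $q_{T^kx}$.

\proofstep{Remaining records with $\ell_i\le\kappa_1n$}
Put $\delta=d_i^{1-3\eta}$.
For large $L_0$ we have $D(c(T^ix),\delta)\subset D(w_i,2\delta)$ and
\[
 \Phi_i(2\delta)\le3^de^{3d\eta\ell_i}|h_i|d_i.
\]
As $\Delta_i>6d\eta\ell_i$, equations \eqref{eq:jump} and \eqref{eq:linear} give $\Phi_{i,k}(2\delta)\le d_k$ for $i<k<b'$, again for large $L_0$.

Let $j\in(i,b')$ be a good time of the same class with $\ell_j\ge(1-\eta)\ell_i$ and $j-i\le\kappa_1n$.
Then $Q_{j-i,T^ix}$ maps $D(c(T^ix),\delta)$ into the disk about $c(T^jx)$ of radius
\[
 2d_j+2d_i\le4d_i^{1-\eta}\le\delta^{1+\eta}.
\]
This is a trap.
Since $i$ is good, $j-i>(\ell_i/2)^3$.

Consequently, each class has at most $1+1/\kappa_1+8n/L^3$ of these records with $L<\ell_i\le L/(1-\eta)$.
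Sum over $L=L_0(1-\eta)^{-l}\le\kappa S$.
The contribution to \eqref{eq:shallow} is $O(\kappa S/\kappa_1+n/L_0^2)$, with a constant independent of $L_0$ and $\kappa$.

\proofstep{Remaining records with $\ell_i>\kappa_1n$}
Suppose that $i<j$ are two such records of the same class, and that $p=j-i\le\kappa_2n$, where $\kappa_2\le\kappa_1$.
Put $X=T^ix$.
Then $|Q_{p,X}(c(X))-c(T^pX)|\le C^pe^{-\kappa_1n}$.
Moreover, $Q_{p,X}$ is bounded by $R+1$ on $D(c(X),C^{-p})$ and is critical at $c(X)$.
If $\kappa_2$ is small, the Schwarz lemma gives a trap of period $p$ and radius $e^{-\kappa_1n/4}$, which goodness excludes.
So each class has at most $1+1/\kappa_2$ of these records.
Their contribution to \eqref{eq:shallow} is $O(\kappa S/\kappa_2)$.

Choosing first $L_0$ large and then $\kappa$ small proves \eqref{eq:shallow}.
\end{proof}

\begin{lemma}\label{lem:pairs}
For every integer $P\ge2$ there are $\eps,\theta>0$ with the following property.
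For large $n$ and $\xi$ in a set of probability at least $1/4$, there are $P$ times $i\in[a_\eps,b)$ with $\theta S\le\ell_i\le S/\theta$, any two of which, $i<j$, satisfy
\begin{equation}\label{eq:pair}
 \ell_j\ge24d\,\ell_i,\qquad
 \Phi_{i,k}(2d_i)\le e^{-\theta S}\quad(i\le k\le j),\qquad
 \Phi_{i,j}(2d_i)\le d_j^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Discard a set of probability $1/8$ so that $\sum_{a\le k<b}\ell_k\le C_2S$.
We first note how the radii respond to an enlargement.
Suppose that $\Phi_{i,k}(t)\le e^{-\beta S}$ for $i\le k\le j$, where $a\le i\le j\le b$, and put $D=2d^{4C_2/\beta}$.
For large $n$,
\begin{equation}\label{eq:enlarge}
 \Phi_{i,k}(\lambda t)\le\lambda^D\Phi_{i,k}(t)\quad(i\le k\le j)
 \qquad\text{if }\lambda\ge2\text{ and }\lambda^D\le e^{\beta S/2}.
\end{equation}
Indeed, at most $4C_2/\beta$ steps have $\ell_k\ge\beta S/4$, and each of them raises the ratio of the two radii at most to the power $d$.
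Every other step multiplies the ratio by at most $(1+e^{-\beta S/4})^{d-1}$.

Put $i_0=b$.
Obtain $i_l$ from Lemma~\ref{lem:record} with $b'=i_{l-1}$ and constants $\eps_l,\kappa_l$.
We take $\eps_l$ small in terms of all earlier constants, with $\sum2\eps_l\le1/8$, and we take $(\kappa_l)$ decreasing.
The lemma applies at each stage, because (D2) gives $r_{i_{l-1}}\le e^{-\kappa_{l-1}S/2}$.

Let $i=i_l$ and $i\le k\le i_{l-1}$.
By \eqref{eq:record}, there is a constant $\theta_l>0$ with
\[
 d_ie^{v_k-v_i}\le\min\{e^{-\eps_l(k-i)},\,C^{k-i}e^{-\kappa_lS}\}\le e^{-2\theta_lS}.
\]
By (D2), $r_k\le e^{-\theta_lS}$ on this interval.
Apply \eqref{eq:linear} to a small constant multiple of $d_i$, and then apply \eqref{eq:enlarge}.
This gives
\[
 \Phi_{i,k}(2d_i)=O(d_ie^{v_k-v_i})\le\min\{e^{-\theta_lS},\,e^{4\eps_lS}r_k\}
 \qquad(i\le k\le i_{l-1}).
\]

For $l\ge2$ we continue from time $i_{l-1}$.
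By (D2), \eqref{eq:linear} applies to $t=e^{-\eps_lS}r_{i_{l-1}}$.
Use \eqref{eq:enlarge} with $\lambda=e^{5\eps_lS}$ and $\beta=\min_{l'<l}\theta_{l'}$.
The exponent $D$ does not depend on $\eps_l$.
So, if $\eps_l$ is small enough,
\[
 \Phi_{i,k}(2d_i)\le e^{5D\eps_lS}r_k\le r_k^{2/3}
 \le\min\{e^{-\beta S/2},\,d_k^{1/2}\}\qquad(i_{l-1}\le k<b).
\]

Finally, among any $\lceil24dC_2/\kappa_l\rceil+1$ consecutive terms following $i_l$ in this sequence, one has depth $\ell\le\kappa_lS/24d$.
Thus a number of terms independent of $n$ and $\xi$ suffices to select $P$ times satisfying \eqref{eq:pair}.
\end{proof}

\section{Transfer to the limit manifold}\label{sec:transfer}

For $X\in M$, put $\Theta_k=\iota_X^{-1}T^k\iota_{T^{-k}X}:\BB\to2^{-k}\BB$.
The operators $\mathcal L^k\varphi=\varphi\circ\Theta_k$ on the Bergman space of $\BB$ are the products of a bounded compact cocycle over $T^{-1}|_M$.
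Call $X$ \emph{regular} if Theorem~\ref{thm:Ruelle} holds at $X$ for this cocycle and all its exterior powers.
Almost every $X$ is regular.

At a regular point, put $\chi(\varphi)=-\lim k^{-1}\log\|\mathcal L^k\varphi\|\in[0,\infty]$.
Call $\varphi_1,\dots,\varphi_s$ \emph{adapted} if their exponents are finite and those of equal exponent are linearly independent modulo vectors of larger exponent.
For such a family,
\begin{equation}\label{eq:regular}
 \Bigl\|\mathcal L^k\sum_l\beta_l\varphi_l\Bigr\|
 =e^{o(k)}\max_l|\beta_l|e^{-k\chi(\varphi_l)},
\end{equation}
uniformly in the coefficients.
To see the lower bound, complete the family to an adapted basis modulo the vectors of exponent greater than $\max_l\chi(\varphi_l)$.
The exterior product of this basis is not orthogonal to the top eigenvector of the corresponding exterior power.
Its exponent is therefore the sum of the individual exponents, so the angles between the images decay subexponentially.

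In the next two lemmas we fix a regular $X$ and the following data along an infinite set of integers $n$:
\begin{itemize}
\item times $i\le n$ with $\liminf i/n>0$;
\item sets $E_n\subset\BB$ whose measures are bounded below;
\item for $y\in E_n$, a critical point $u_n(y)$ of $q_{z(y)}$, where $z(y)=\iota_X\Theta_i(y)$, such that $u_n\to u_*$ uniformly for some constant $u_*$.
\end{itemize}
Then $u_*$ is critical for $q_X$, and $|u_n-u_*|=O(2^{-i/d})$.
Call a sequence of polynomials $P_n(y',u)$ \emph{tame} if the degrees are bounded and the coefficients are at most $e^{O(n)}$ in modulus.

\begin{lemma}\label{lem:hull}
If $(P_n)$ is tame and $|P_n(\Theta_iy,u_n(y))|\le e^{-\beta n}$ on $E_n$, then $|P_n(0,u_*)|\le e^{-\beta n+o(n)}$.
\end{lemma}

\begin{proof}
Otherwise pass to a subsequence on which $|P_n(0,u_*)|\ge e^{-\beta'n}$, with $\beta'<\beta$, and on which $i/n\to t>0$.

\proofstep{A valued field}
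On the set of pairs $(n,y)$ with $y\in E_n$, choose an ultrafilter containing every set whose complement has $n$th section of measure tending to zero.
For a complex function $\phi$ of $(n,y)$, let $\val\phi$ be the limit of $-n^{-1}\log|\phi|$ along the ultrafilter.
The functions with $\val>-\infty$, modulo those with $\val=+\infty$, form a valued field $\mathbb L$ in which $\C$ is trivially valued.
This is Robinson's construction of an asymptotic field.

Let $\mathbb K\subset\mathbb L$ be the subfield given by functions of $n$ alone.
Let $\mathcal R\subset\mathbb L$ be the ring given by the functions $\varphi(\Theta_iy)$, with $\varphi$ bounded and holomorphic on $\BB$.
The function $u=u_n(y)$ is integral over $\mathcal R$.
Put $\mathcal R'=\mathcal R[u]$.

If the bounded functions $\varphi_l$ are adapted and $\beta_l\in\mathbb K$, then
\begin{equation}\label{eq:orthogonal}
 \val\sum_l\beta_l\,\varphi_l(\Theta_iy)=\min_l\bigl(\val\beta_l+t\chi(\varphi_l)\bigr).
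\end{equation}
Indeed, let $\phi_n$ be this sum divided by $\max_l|\beta_l|e^{-i\chi(\varphi_l)}$.
Equation \eqref{eq:regular} for $k=i$ gives $|\phi_n|\le e^{o(n)}$ locally uniformly on $\BB$.
For $k=i+1$ it gives $\sup_{\BB/2}|\phi_n|\ge e^{-o(n)}$.
By compactness of plurisubharmonic functions and the maximum principle, $n^{-1}\log|\phi_n|\to0$ in $L^1_{\rm loc}$, and hence in measure.
This proves \eqref{eq:orthogonal}.
A function $\varphi$ with $\chi(\varphi)=\infty$ gives zero in $\mathbb L$.

\proofstep{Adjoining the critical point}
Work in the associated graded ring
\[
 \gr\mathbb L=\bigoplus_{s\in\mathbb R}\{\val\ge s\}/\{\val>s\},
\]
which is an integral domain.
Equation \eqref{eq:orthogonal} says that $\gr\mathcal R$ and $\gr\mathbb K$ are linearly disjoint over $\C$.
The ring $\gr\mathcal R'$ is algebraic over $\gr\mathcal R$, as one sees by keeping the terms of least valuation in a monic equation.
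Hence the fraction fields of $\gr\mathcal R'$ and $\gr\mathbb K$ are algebraically independent over $\C$.
Over an algebraically closed field, algebraically independent extensions are linearly disjoint \cite[Chapter~VIII, \S\S3--4]{Lang}.
It follows that
\begin{equation}\label{eq:cover}
 \val\sum_l\beta_lg_l=\min_l(\val\beta_l+\val g_l)
\end{equation}
whenever $\beta_l\in\mathbb K$ and the $g_l\in\mathcal R'$ have initial forms that are linearly independent over $\C$.

The nonconstant monomials of bounded degree in $\Theta_iy$ and $u-u_*$ span a finite-dimensional complex subspace of $\mathcal R'$, on which the valuation is positive.
Choose a basis $(g_l)$ of this subspace with independent initial forms.
In $\mathbb L$ we have
\[
 P_n(\Theta_iy,u)=P_n(0,u_*)\cdot1+\sum_l\beta_lg_l,\qquad\beta_l\in\mathbb K.
\]
By \eqref{eq:cover}, the left side has valuation at most $\beta'$.
By hypothesis its valuation is at least $\beta$, a contradiction.
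\end{proof}

\begin{lemma}\label{lem:transfer}
Let $p\le n$ and $t\in\overline{D(0,1)}$ depend on $n$, and put
\[
 W_k(y)=Q_{k,z(y)}(u_n(y)+t),\qquad W_k^*=Q_{k,X}(u_*+t).
\]
Suppose that $|W_k(y)-b_k|\le e^{-\theta n}$ for $0\le k\le p$ and $y\in E_n$, where $\theta>0$ and the numbers $b_k\in\overline{D(0,R)}$ are independent of $y$.
Then $|W_p^*-b_p|\le e^{-\theta n/2}$ for large $n$.
If also $|q'_{T^pz(y)}(W_p(y))|\le e^{-\beta n}$ on $E_n$, then $|q'_{T^pX}(W_p^*)|\le e^{-\beta n+o(n)}$.
\end{lemma}

\begin{proof}
Call a sequence of times $k=k(n)\le p$ \emph{approximable} if for every $s>0$ there is a tame sequence with
\[
 |W_k(y)-P_n(\Theta_iy,u_n(y))|\le e^{-sn}\ \text{ on }E_n,\qquad
 |W_k^*-P_n(0,u_*)|\le e^{-sn}.
\]
In that case, Lemma~\ref{lem:hull} applied to $P_n-b_k$ gives $|W_k^*-b_k|\le e^{-\theta n/2}$.
The time $0$ is approximable, with $P_n=u+t$.

Choose $0<\theta'<\theta/3$ with $2^{-i}\le e^{-\theta'n}$.
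There is $\eps>0$ such that, for $l\le\eps n$ and $k+l\le p$, the function
\[
 (y',w)\longmapsto Q_{l,T^k\iota_X(y')}(w)
\]
is bounded by $R+2$ on the polydisk of radius $e^{-\theta'n/2}$ about $(0,b_k)$.
This follows by comparison with one of the bounded orbits $W_k(y),\dots,W_{k+l}(y)$, since errors grow at most like $C^l$.

The Taylor polynomials of this function of a fixed degree $D$ are therefore tame.
On the polydisk of radius $e^{-\theta'n}$, they approximate it to within $O(e^{-D\theta'n/2})$, and its Lipschitz constant is $e^{O(n)}$.
Substituting $P_n$ for $w$ shows that $k+l$ is approximable whenever $k$ is.
After a bounded number of steps, $p$ is approximable.
This proves the first assertion.

For the second, make one more Taylor substitution in $q'_{T^p\iota_X(y')}(w)$ and apply Lemma~\ref{lem:hull}.
\end{proof}

\section{Recurrent bases: proof of Theorem~\ref{thm:A}}\label{sec:proof}

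\subsection{The vertical derivative is subexponential}

Let $\omega_k$ be the norm of the differential of $w_k$ in the variables $(y,\zeta)$, and put $\Omega_k=\sup_{\V'}\omega_k$.
These quantities are uniformly bounded, and
\begin{equation}\label{eq:omega}
 \omega_{k+1}=|h_k|\,\omega_k+O(2^{-k}).
\end{equation}

\begin{proposition}\label{prop:thick}
For every descent there are $\eps,\theta>0$ and, along a subsequence, times $a_\eps<k<j<b$ such that $\Omega_k\ge e^{-o(n)}$ and $\Omega_j\le e^{-\theta n}$.
\end{proposition}

\begin{proof}
\proofstep{Choice of a pair of times}
Take the classes of Section~\ref{sec:classes} for $\eta=1/4$ and $\mu=1$.
Apply Lemma~\ref{lem:pairs} with $P$ larger than their number.
By \eqref{eq:depth} and (D1), the probability that some $k\in[a,b)$ has $\ell_k\ge\theta S$ and $\nn_k<\theta'S$ is at most
\[
 C\sum_{\nn_k<\theta'S}(\nn_k/\theta S)^2=O(\theta'/\theta^2).
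\]
This is less than $1/8$ for small $\theta'$.
Only boundedly many $k\in[a,b)$ have $\nn_k\ge\theta'S$.

We can therefore find two such times $i<j$ of one class, a number $L\ge\theta S$, and a set $E'$ of probability bounded below, such that \eqref{eq:pair} holds and $L\le\ell_i\le2L$ on $E'$.
Here $i$, $j$ and $L$ are independent of $\xi$.
Pass to a subsequence on which the class is fixed, and put $p=j-i$.

On a polydisk slightly larger than $\V'$, the functions $h_i$ and $h_j$ are exponentially small in $n$.
So $w_i$ is exponentially close to $\Crit q_{T^ix}$, a finite set independent of $(y,\zeta)$, and similarly for $w_j$.
By connectedness and Cauchy's estimate, $\Omega_i$ and $\Omega_j$ are exponentially small.

Suppose that the proposition fails.
After decreasing $\theta$, we then have
\begin{equation}\label{eq:flat}
 \Omega_k\le e^{-\theta n}\qquad(i\le k\le j).
\end{equation}

\proofstep{Choice of a fiber}
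We remove two sets of small measure from $E'$, keeping its probability bounded below.
First, we require distinct critical points of $q_{T^jx}$ to be separated by a fixed positive distance.
Second, by Proposition~\ref{prop:traps}, we may require that $T^ix$ have no trap of period $p$ and radius at most $e^{-\theta n}$.

By Fubini's theorem, there is a constant $c_0>0$ such that the $x$-section of $E'$ has measure at least $c_0$ for a set of $x$ of measure at least $c_0$.
The images of these sets under $T^i$ have the same measures, so their upper limit has positive measure.
Choose a regular point $X$ in it, and pass to the corresponding subsequence.

Take $x=T^{-i}X$.
Using the chart $\iota_x$, we obtain sets $E_n\subset\BB$ of measure bounded below, and for each $y\in E_n$ a point of $E'$ over $\iota_x(y)$.
Let $u_n(y)$ be a critical point of $q_{z_i}$ nearest to $w_i$ at that point.
By \eqref{eq:classlimit}, $u_n\to u_*=c(X)$.
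We are now in the situation of Section~\ref{sec:transfer}.
If the variable $y$ is absent, the orbits already lie over $M$ and no transfer is needed.

\proofstep{Construction of a trap}
Choose $C_3\ge1$ so that, for $n$ steps, the images of $D(w_i,2e^{-C_3n})$ stay within $e^{-n}$ of the orbit.
Put
\[
 \delta=\max\{e^{-2L},e^{-C_3n}\},
\]
and assume that $n^{-1}\log\delta$ converges.
The limit is finite and negative.

If $|t|<\delta$, then $|u_n+t-w_i|<\max\{2d_i,2e^{-C_3n}\}$.
By \eqref{eq:pair} and \eqref{eq:flat}, Lemma~\ref{lem:transfer} applies, with $b_k$ equal to the value of $w_{i+k}$ at any fixed point of $\V'$ over $x$.
Since the sequence of values $t$ is arbitrary, $Q_{p,X}$ is bounded by $R+1$ on $D(c(X),\delta)$ for large $n$.

Now take $t=0$.
By \eqref{eq:pair}, $W_p(y)$ lies within $2d_j^{1/2}\le2\delta^{6d}$ of $\Crit q_{z_j}$.
The second assertion of Lemma~\ref{lem:transfer} places $Q_{p,X}(c(X))$ within $\delta^5$ of $\Crit q_{T^pX}$.
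The first assertion, \eqref{eq:classlimit} and the separation of the critical points show that the nearby critical point is $c(T^pX)$.
The Schwarz lemma at the critical point $c(X)$ now gives
\[
 Q_{p,X}\bigl(D(c(X),\delta^3)\bigr)\subset D\bigl(c(T^pX),\delta^5+C\delta^4\bigr)
 \subset D\bigl(c(T^pX),\delta^{15/4}\bigr).
\]
This is a trap of period $p$ and radius $\delta^3\le e^{-\theta n}$, contrary to the choice of $X$.
\end{proof}

\begin{theorem}\label{thm:subexp}
We have $\Ex|v_n|=o(n)$.
\end{theorem}

\begin{proof}
Put $s_k=\Ex|v_k|$, and suppose that $s_{n'}\ge\gamma n'$ for infinitely many $n'$, where $\gamma>0$.

\proofstep{The first descent}
Let $n\in[1,n']$ maximize $s_k/\sqrt k$.
Then $n\to\infty$, $s_n\ge\gamma n$, and $s_k\le s_n\sqrt{k/n}$ for $k\le n$.
Take
\[
 S=\max\{n,s_n\},\qquad a=0,\qquad b=n,\qquad r_k=e^{v_k}.
\]
Condition (D1) follows from \eqref{eq:depth} and $\ell_k\le C-\log|h_k|$.
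Condition (D3) holds with $a_\eps=\lfloor\min\{\eps,1/2\}^4n\rfloor$, by Markov's inequality.
Equation \eqref{eq:psh} for $\partial_\zeta w_n$ gives $r_n\le e^{-\kappa_0S}$ on $\V'$.

For fixed $(x,y)$, apply the gradient bound of \eqref{eq:psh} in the variable $\zeta$ to $w_k-u$, for each $u\in\Crit q_{z_k}$.
By Cauchy's estimate, $\nn(w_k-u)$ is at most a constant times the mean of $1+|v_k|$ in $\zeta$.
Hence $\Ex(r_k/d_k)=O(S)$.
Outside a set of probability $o(1)$, we obtain $r_k\le S^3d_k$ for all $k<n$.
This proves (D2).

Proposition~\ref{prop:thick} now gives new times $a<j\le n$ with
\[
 \liminf a/n>0,\qquad\Omega_a\ge e^{-o(n)},\qquad\Omega_j\le e^{-\theta n}.
\]

\proofstep{The second descent}
Choose $\beta>0$ with $2^{-a/d}\le e^{-4\beta n}$.
For a small $\gamma'<\min\{\theta,\beta\}$, let $b$ be the first time after $a$ with $\Omega_b\le e^{-\gamma'n}$.
For $a\le k<b$, equation \eqref{eq:psh}, applied to the largest partial derivative, gives
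\[
 \Ex|\log\omega_k|=O(\gamma'n),\qquad
 \Prob(\omega_k<e^{-\beta n})=O(\gamma'/\beta).
\]
By \eqref{eq:omega}, if $\omega_k<e^{-2\beta n}$, then $\omega_{k'}<e^{-\beta n}$ for $k\le k'\le k+c_1n$, where $c_1>0$ is independent of $\gamma'$.
Such an event is thus detected at one of $O(1/c_1)$ fixed times in $[a,b)$.
If $\gamma'$ is small, then with probability at least $3/4$,
\begin{equation}\label{eq:above}
 \omega_k\ge e^{-2\beta n}\qquad(a\le k<b).
\end{equation}

Next apply the gradient bound in the variables $(y,\zeta)$ to $w_k-u$, for $u\in\Crit q_{T^kx}$.
As before, outside a set of probability $o(1)$ we obtain $\omega_k\le n^3(d_k+Ce^{-4\beta n})$ for $a\le k<b$.
Let $E$ be the set where this and \eqref{eq:above} hold, and where no $h_k$ vanishes.
On $E$ we have $\omega_k\le2n^3d_k$.

Take $S=n$ and $r_k=\omega_ae^{v_k-v_a}$.
By \eqref{eq:omega} and \eqref{eq:above}, $r_k=(1+o(1))\omega_k$ for $a\le k<b$, and $r_b\le e^{-\gamma'n/2}$.
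This gives (D2).
On $E$ we also have
\[
 \sum_{a\le k<b}\ell_k\le Cn+\log(r_a/r_{b-1})+\ell_{b-1}=O(n),
\]
so (D1) follows from \eqref{eq:depth}.
For (D3), let $a_\eps$ be the last $k\in[a,b)$ with $\Omega_k\ge e^{-c_2\eps^2n}$, where $c_2>0$ is a small constant, and use \eqref{eq:psh}.

For this descent, $\Omega_k<e^{-c_2\eps^2n}$ whenever $a_\eps<k<b$.
This contradicts Proposition~\ref{prop:thick}.
\end{proof}

\subsection{Reaching the limit manifold}

That sufficiently large vertical disks reach the limit fibers is an idea going back to Lilov \cite{Lilov}; see also \cite{Ji20,JS}.
We need it in the following form.

\begin{lemma}\label{lem:bulge}
Let $N'$ be $N$ or $M$, and let $U'$ be a component of the relative interior $\B'$ of $K\cap(N'\times\C)$.
Suppose that $n^{-1}\log|Q_{n,z}'(w)|\to0$ in $L^1$ on a nonempty open subset of $U'$.
Then, for every orbit $(z_n,w_n)$ starting in $U'$ and all large $n$, the points $(z_n,w_n)$ and $(\rho z_n,w_n)$ belong to one component of $\B$.
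\end{lemma}

\begin{proof}
The functions $v_n=\log|Q'_{n,z}(w)|$ are plurisubharmonic and locally uniformly bounded above on $U'$.
By compactness and the maximum principle, $v_n/n\to0$ in $L^1_{\rm loc}(U')$.

Let $\delta(z,w)$ be the radius of the largest vertical disk about $(z,w)$ contained in $\B'$.
Over a coordinate ball, $\B'$ is the interior of an intersection of pseudoconvex sets $\{|Q_{n,z}(w)|<R+1\}$.
Hence $-\log\delta$ is plurisubharmonic.
Landau's covering theorem for bounded functions gives $-\log\delta\circ F^n\le C-2v_n$ locally on $U'$.
By the submean inequality, $\delta\circ F^n\ge e^{-o(n)}$ locally uniformly.

Through the given initial point, choose a small holomorphic section $x\mapsto(z(x),w_0)$ in $U'$ with $\rho z(x)=x$.
Write $(z_k(x),w_k(x))$ for its orbit.
Let $D_k$ be the component containing $w_k(x)$ of the interior of the slice of $K$ over $z_k(x)$.
It is bounded and simply connected, and $q_{z_k(x)}(D_k)\subset D_{k+1}$.
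By Koebe's theorem, the hyperbolic density of $D_k$ is at most $e^{o(k)}$ within hyperbolic distance $2$ of $w_k(x)$, uniformly in $x$.

Consider the open subset of $N\times\C$ consisting of the points $(z',w')$ such that, for some $x$,
\[
 \rho z'=T^nx,\qquad|z'-\rho z'|<C2^{-n},\qquad|w'-w_n(x)|<2^{-n}.
\]
Their fiber orbits are pseudo-orbits of $(q_{z_k(x)})_{k\ge n}$ with errors $O(2^{-k})$.
For large $n$, the sum of these errors in the hyperbolic metrics is less than one.
By Schwarz--Pick, the orbits remain in the domains $D_k$.
The open set therefore lies in $K$.
If $C$ is large, it contains a path from $(z_n,w_n)$ to $(\rho z_n,w_n)$.
\end{proof}

\begin{theorem}\label{thm:model}
A skew product of the form \eqref{eq:skew} over a base $N$ as in Lemma~\ref{lem:base} has no wandering component of $\B$.
\end{theorem}

\begin{proof}
Let $U$ be wandering.
By Theorem~\ref{thm:subexp} and Lemma~\ref{lem:bulge} with $N'=N$, a forward component of $U$ meets $M\times\C$.
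Replace $U$ by this component.
Let $U^0$ be a component of the relative interior of $K\cap(M\times\C)$ that meets $U$.

Apply Theorem~\ref{thm:subexp} to a polydisk in $U\cap U^0$, and then Lemma~\ref{lem:bulge} with $N'=M$.
Every point of $U^0$ has an iterate in $\B$, and so lies in $\B$.
Hence $U^0\subset U$.

Since $T|_M$ preserves Lebesgue measure, Theorem~\ref{thm:Ye} shows that $U^0$ is eventually periodic.
The map $f$ is proper and open, so it sends components onto components.
Thus $f^a(U^0)=f^b(U^0)$ for some $a<b$.
Then $F^a(U)$ meets $F^b(U)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that the orbit of a point of $\pi(U)$ accumulates in $V$.
Apply Lemma~\ref{lem:base} with $O=\pi(U)$.
A forward component of $U$ meets $N\times\C$.
Any component of this intersection is wandering for the restriction of the corresponding iterate of $F$.
This contradicts Theorem~\ref{thm:model}.
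\end{proof}

\section{Application: fibered endomorphisms of projective space}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The coefficient of $w^d$ in $q$ is nonzero, and $[0:1]$ is a superattracting fixed point of $F$.
The components of its basin are preperiodic.
So the orbit of $U$ lies in the compact complement of this basin, where $\pi$ is a submersion.
It follows that $(T^n)$ is normal on $\pi(U)$.

Suppose that the orbit of a point of $\pi(U)$ accumulates in the Fatou set of $T$.
Take $N$ from Lemma~\ref{lem:base}, and pass to the corresponding iterate.

Over the Fatou set of $T$, the Green function of $P$ is pluriharmonic \cite{Ueda}.
Hence there are local holomorphic sections of $\C^{m+1}\setminus\{0\}\to\PP^m$ on which it vanishes.
They are unique up to unimodular constants.
Their monodromy on $N$ is a unitary character of $\pi_1(N)=\pi_1(M)$.
It is canceled by a product of real powers of the functions $e_l\circ\rho$, where the $e_l$ are the annular coordinates on $M$.
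We obtain a holomorphic section $s$ over $N$ whose norm is bounded above and below.

Write $P(s(z))=\lambda(z)s(Tz)$.
In the coordinates $[s(z):w]$, the map $F$ becomes
\[
 (z,w)\longmapsto\bigl(Tz,\ q(s(z),w)/\lambda(z)\bigr),
\]
which has the form \eqref{eq:skew}.
Its set $\B$ lies in the Fatou set of $F$, and it meets a forward component of $U$.
Theorem~\ref{thm:model} now shows that $U$ is not wandering.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The extension of $F$ to $\PP^2$ is fibered over $p:\PP^1\to\PP^1$.
By Sullivan's theorem and the classification of periodic components, a Fatou orbit of $p$ accumulates in the Fatou set unless it lies in a parabolic basin.
\end{proof}

\begin{example}
Let $p_1,\dots,p_m$ be polynomials of degree $d\ge2$ without parabolic cycles.
Let $q(z_1,\dots,z_m,w)$ be any polynomial of total degree $d$ in which $w^d$ occurs.
Then
\[
 F(z_1,\dots,z_m,w)=\bigl(p_1(z_1),\dots,p_m(z_m),q(z_1,\dots,z_m,w)\bigr)
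\]
has no wandering Fatou component in $\PP^{m+1}$.

Indeed, let $G_l$ be the Green function of $p_l$, and suppose that $U$ is wandering.
If $\max_lG_l(z_l)$ is positive somewhere on $\pi(U)\cap\C^m$, then at some point of this set the maximum is positive and attained by only one index.
The orbit of that point converges to a superattracting fixed point of the base.
Otherwise $\pi(U)\cap\C^m$ lies in a product of bounded Fatou components, where orbits are relatively compact in the Fatou set.
Both cases contradict Theorem~\ref{thm:B}.

For instance, take $p_1(z)=\lambda z+z^d$ with Brjuno multiplier $\lambda$, and $p_2(z)=\mu z+z^d$ with $|\mu|<1$.
The first has no parabolic cycle, by the proof of \cite[Corollary~9.1]{Ye}.
For the second, all finite critical points are attracted to $0$, by symmetry.
This gives endomorphisms of $\PP^3$ without wandering components whose base has a semi-Siegel fixed point and whose fiber critical orbits are unrestricted.
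\end{example}

\end{document}
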